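\documentclass[12pt,twoside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,bbm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\erf}{erf}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbbm{1}}

\title[A closed form for correlations in TSSCPPs]
{A closed form for correlations in totally symmetric self-complementary plane partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Totally symmetric self-complementary plane partitions (TSSCPPs) are the perfect matchings of a non-bipartite planar graph. Ayyer and Chhita expressed its inverse Kasteleyn matrix as a sixfold sum of fourfold contour integrals. We show that, up to explicit single integrals, it is one double contour integral, whose integrand factors into two Christoffel--Darboux expressions built from the refined enumeration of alternating sign matrices. We extend the formula to the two weights of the doubly refined enumeration. For uniform TSSCPPs, we deduce the limit shape conjecture of Ayyer and Chhita, the Airy fluctuations of the frozen boundary, their crossover at the free boundary, and the dyadic rationality of all limiting correlations at the centre of the hexagon.
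\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A totally symmetric self-complementary plane partition (TSSCPP) of order $n$ is a lozenge tiling of the regular hexagon of side $2n$ which is invariant under all twelve symmetries of the hexagon. Mills, Robbins and Rumsey~\cite{MRR86} conjectured, and Andrews~\cite{And94} proved, that there are
\[
A_n=\prod_{i=0}^{n-1}\frac{(3i+1)!}{(n+i)!}
\]
of them. This is also the number of $n\times n$ alternating sign matrices (ASMs)~\cite{Zei96a,Kup96}. Zeilberger~\cite{Zei96b} counted ASMs by the position of the $1$ in the top row, and Stroganov~\cite{Str06} by the positions in the top and bottom rows. Fonseca and Zinn-Justin~\cite{FZ08} matched the latter count with a two-parameter weighting of TSSCPPs.

Correlations in a uniformly random TSSCPP were first computed by Ayyer and Chhita~\cite{AC21}. In their main theorem, an entry of the inverse Kasteleyn matrix is a sixfold sum of fourfold contour integrals. They point out that this form is inconvenient for asymptotics, conjecture that the frozen boundary is a circular arc, and predict Airy statistics along it. Two special families of entries have been analysed since. Ayyer, Chhita and Johansson~\cite{ACJ23} treated those along the free boundary and found GOE Tracy--Widom fluctuations there. Akyazi-Zavadski, Berestycki and Chhita~\cite{ABC26} simplified the formula and proved that certain entries near the centre are rational functions of $n$. They left open whether the limits are dyadic rationals, as Romik's conjectures on percolation~\cite{Rom14} suggest. On the ASM side, Liao~\cite{Lia26} has obtained the Airy line ensemble at the edge from a Fredholm Pfaffian with a double contour integral kernel.

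In this paper we remove all the sums, for every pair of vertices, and we allow the two weights of~\cite{FZ08}. The only non-elementary ingredient of the answer is the generating polynomial of the refined ASM numbers. Thus a boundary statistic of ASMs determines every correlation of TSSCPPs. Our proof does not use the formula of~\cite{AC21} and needs no computer algebra. The new formula is suited to steepest descent, and we use it to prove the conjecture and the prediction of~\cite{AC21}. It also answers the question of~\cite{ABC26}.

Several of our tools come from elsewhere. The three-term functional equation \eqref{eq:three} is a form of Stroganov's equation~\cite{Str06}, and integrals like \eqref{eq:h} describe quasi-invariants of the symmetric group~\cite{FV03}. The weights are inserted by the classical Christoffel transformation. Lemma~\ref{lem:growth} uses a Tur\'an-type inequality familiar from orthogonal polynomials, and the saddle point analysis follows the scheme of~\cite{OR03}.

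Section~\ref{sec:graphs} describes the graph, and Section~\ref{sec:summary} states the results. We establish the properties of the integrand in Section~\ref{sec:kernel} and prove the formula in Section~\ref{sec:main}. The identities for the refined ASM polynomials used there are proved in Section~\ref{sec:identities}. The last three sections treat the centre, the limit shape and the edge.

\section{From TSSCPPs to a half-plane graph}
\label{sec:graphs}

Fix $c_0,c_1>0$ and put $c_t=1$ for $t\ge2$. Let $\mathbb G$ be the graph with \emph{even} vertices $e(a,t)$ and \emph{odd} vertices $o(a,t)$, where $a\in\mathbb Z$ and $t\ge0$, whose weighted and oriented edges are given by the antisymmetric operator
\begin{align*}
(KF)(e(a,t))&=F(o(a,t))+c_tF(o(a-1,t))+F(o(a,t-1))\qquad(t\ge1),\\
(KF)(e(a,0))&=F(o(a,0))+c_0F(o(a-1,0))+F(e(a+1,0))-F(e(a-1,0)),\\
(KF)(o(a,t))&=-F(e(a,t))-c_tF(e(a+1,t))-F(e(a,t+1)).
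\end{align*}
It is a honeycomb half-plane bordered by triangles. For $n\ge1$, let $G_n$ be the subgraph induced on
\[
\{o(a,t):\max(t,1)\le a\le 2n-t\}\cup\{e(a,t):\max(t,1)\le a\le 2n+1-t\},
\]
together with the leaf $o(0,0)$ when $n$ is even. Let $K_n$ be the restriction of $K$ to $G_n$. Put $\mathbf b=o(0,0)$ for even $n$ and $\mathbf b=e(1,0)$ for odd $n$.

Under the identification
\[
o(a,t)=(2n-a-t,\,2n+1-a+t),\qquad e(a,t)=(2n+1-a-t,\,2n+1-a+t),
\]
$G_n$ is the graph of~\cite{AC21}, and for $c_0=c_1=1$ the matrix $K_n$ is their Kasteleyn matrix. The perfect matchings of $G_n$ are in bijection with TSSCPPs of order $n+1$~\cite[Section 2]{AC21}. We choose one with probability proportional to the product of its edge weights.

\begin{thm}[\cite{Kas63,MPW63,Ken97}]
\label{thm:local}
The matrix $K_n$ is invertible. Disjoint edges $\x_1\x_2,\dots,\x_{2k-1}\x_{2k}$ all belong to the matching with probability
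\[
\prod_{i=1}^kK_n(\x_{2i-1},\x_{2i})\;\Pf\big(-K_n^{-1}(\x_i,\x_j)\big)_{1\le i,j\le 2k}.
\]
\end{thm}

Call the site $(a,t)$ \emph{occupied} if $o(a,t)$ is not matched to $e(a,t+1)$. The occupied sites with $a\ge1$ form $n$ non-intersecting paths. These start at $(k,k)$ for $1\le k\le n$, take steps $(0,-1)$ and $(1,-1)$, and end freely on the line $t=0$. The weight $c_1$ records the direction of the last step of each path, and $c_0$ records that of one further step, which is forced by parity. Up to taking reciprocals, these are the weights of~\cite{FZ08}.

\section{Summary of results}
\label{sec:summary}

Let $A_{m,k}$ be the number of $m\times m$ ASMs whose top row has its $1$ in column $k$. By~\cite{Zei96b},
\begin{equation}
\label{eq:refined}
A_{m+1,k+1}=A_m\binom{m+k}{m}\binom{2m-k}{m}\Big/\binom{2m}{m}.
\end{equation}
For $m\ge0$ put $\kappa_m=A_{m+1}/A_m$ and
\begin{equation}
f_m(z)=\frac1{A_mz^m}\sum_{k=0}^mA_{m+1,k+1}\Big(\frac z{1+z}\Big)^k.
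\end{equation}
Thus $f_0=1$ and $f_1=\frac1z+\frac1{1+z}$. We also need
\[
\eta(z)=\frac{(1-z)(2+z)(1+2z)}{z(1+z)},\qquad \mu(z)=\frac{2z}{(1+z)(2+z)},
\]
\begin{equation}
D_m(z,w)=\frac{\eta(z)f_{m+1}(z)f_m(w)-f_m(z)\eta(w)f_{m+1}(w)}{\kappa_m}.
\end{equation}

The vertices enter through elementary functions that do not depend on $n$. With $\Pi_t(z)=\prod_{s=0}^{t-1}(-1-c_sz)$, let
\begin{equation}
\chi_{e(a,t)}(z)=z^{a-1}\frac{z+c_0}{1-z^2}\,\Pi_t(z),\qquad
\chi_{o(a,t)}(z)=z^{a-1}\prod_{s=1}^t\frac{-z}{z+c_s}.
\end{equation}
Let $\epsilon_\pm$ vanish at odd vertices, let $\epsilon_\pm(e(a,t))=(\pm1)^a\Pi_t(\pm1)$, and put $B=(\epsilon_+-\epsilon_-)/2$. Finally, let $\Gamma$ vanish on pairs of odd vertices, and set
\begin{align*}
\Gamma(e(a,t),o(a',t'))&=-\Gamma(o(a',t'),e(a,t))=-\one_{t>t'}\,[z^{a'-a}]\prod_{t'<s<t}(-1-c_sz),\\
\Gamma(\x,\y)&=\Res_{w=0}\frac{w^{a'-a}\,\Pi_t(1/w)\Pi_{t'}(w)}{1-w^2}-\big(\epsilon_+(\x)-B(\x)\big)B(\y)
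\end{align*}
for $\x=e(a,t)$ and $\y=e(a',t')$. We state the uniform case of the main result first.

\begin{thm}
\label{thm:uniform}
Let $c_0=c_1=1$ and
\begin{equation}
\label{eq:Kuniform}
\cK_n(z,w)=\mu(z)\mu(w)\frac{D_n(z,w)D_{n-1}(z,w)}{\eta(z)^2-\eta(w)^2},\qquad
\cP_n(z)=\frac{\mu(z)f_n(z)f_{n+1}(z)}{\kappa_n}.
\end{equation}
Put $\Phi_n(\x)=\Res_{z=0}\chi_\x(z)\cP_n(z)$. For all vertices $\x,\y$ of $G_n$ other than the leaf $o(0,0)$, and small $\varepsilon>0$,
\begin{equation}
\label{eq:main}
\begin{split}
K_n^{-1}(\x,\y)={}&\Gamma(\x,\y)+\Phi_n(\x)B(\y)-B(\x)\Phi_n(\y)\\
&-\frac1{(2\pi\ii)^2}\oint_{|w|=2\varepsilon}\oint_{|z|=\varepsilon}\chi_\x(z)\chi_\y(w)\cK_n(z,w)\,\dd z\,\dd w.
\end{split}
\end{equation}
\end{thm}

To include the weights, define
\[
\ell_c(z)=c-(1-c)^2\frac{1+z}{z^2},\qquad Q_c(z)=\ell_c(z)\,\ell_c(1/z)\,\ell_c(-1-z).
\]
Put $D_m^1=D_m$. For $c\ne1$ put $z_c=c/(1-c)$, note that $f_m(z_c)\neq0$, and let
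\[
f_m^c(z)=\frac{D_m(z,z_c)}{f_m(z_c)Q_c(z)},\qquad D_m^c(z,w)=f_m^c(z)f_m(w)-f_m(z)f_m^c(w).
\]
If $c_1=1$, let $(\omega_0,\omega_1)=(1,0)$. If $c_0,c_1\neq1$, let
\[
s_i=\frac{f_n(z_{c_i})}{f_{n-1}(z_{c_i})},\qquad \omega_0=\frac{s_0}{s_0+(-1)^ns_1},\qquad \omega_1=1-\omega_0 .
\]
Call $(c_0,c_1)$ \emph{regular} if this defines $\omega_0$ and $c_0,c_1\notin\{\frac12,2\}$. Regular pairs are dense and $K_n^{-1}$ is continuous in the weights, so all other pairs are reached by a limit.

\begin{thm}
\label{thm:main}
Let $(c_0,c_1)$ be regular and $\nu(z)=\frac{z+c_1}{1+z}\mu(z)\ell_{c_0}(z)\ell_{c_1}(z)$. Put
\begin{equation}
\label{eq:Kweighted}
\cK_n(z,w)=\nu(z)\nu(w)\frac{\big(\omega_0D_n^{c_0}D_{n-1}^{c_1}+\omega_1D_n^{c_1}D_{n-1}^{c_0}\big)(z,w)}{\eta(z)^2-\eta(w)^2}
\end{equation}
and $\cP_n(z)=(1+c_0)\cK_n(z,1)$. Then \eqref{eq:main} holds for all vertices of $G_n$ with first coordinate $a\ge2$. If $c_1=1$, it holds for all those with $a\ge1$.
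\end{thm}

At most five vertices are excluded. Their entries are read off successively from the rows $e(2,1)$, $e(1,1)$, $o(1,1)$, $o(1,0)$, $e(1,0)$ of $K_nK_n^{-1}=\mathbb I$.

The remaining results concern uniform TSSCPPs, so $c_0=c_1=1$. Vertices with fixed coordinates lie near the centre of the hexagon.

\begin{thm}
\label{thm:centre}
Fix vertices $\x,\y$ with $a\ge\max(t,1)$. As $n\to\infty$ with fixed parity, $K_n^{-1}(\x,\y)$ converges to an element of $\mathbb Z[1/2]$. The parity is irrelevant unless $\x$ or $\y$ is of the form $e(a,0)$. In particular, the probability of every finite pattern of lozenges at the centre converges to a dyadic rational.
\end{thm}

The limits have the algebraic generating function \eqref{eq:Rinf}. By the correspondence used in~\cite{ABC26}, the theorem gives Romik's dyadic rationality conjecture for nested arches. That paper reports a forthcoming proof by Romik of his conjectures on percolation.

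For macroscopic limits, assign to $(a,t)$ the \emph{position}
\begin{equation}
p=(X,Y)=\Big(\frac{a+t}{2n},\frac{a-t}{2\sqrt3\,n}\Big)=r(\cos\phi,\sin\phi).
\end{equation}
Positions fill the triangle $0\le\phi\le\pi/6$, $X\le1$, whose side $\phi=\pi/6$ is the free boundary. The rescaled coordinates of~\cite{AC21} are $-2p$, so the curve conjectured there is $r=1$. The next theorem proves that conjecture.

\begin{thm}
\label{thm:shape}
\begin{enumerate}
\item For each $\varepsilon>0$ there are $C,c>0$ such that, with probability at least $1-Ce^{-cn}$, no site with $r\ge1+\varepsilon$ is occupied.
\item Fix $p$ with $0<r<1$ and $0<\phi<\pi/6$. Let $\beta>0$ solve $\cosh\beta=1/r$, and put
\[
\xi=\frac{\sin(\pi/3-\phi+\ii\beta)}{\sin(\phi-\ii\beta)},\qquad
\mathsf S(j,k)=-\frac1{2\pi\ii}\int_{\bar\xi}^{\xi}x^{j-1}(-1-x)^{k-1}\,\dd x,
\]
where the path crosses $(0,\infty)$ if $k\le0$ and $(-\infty,0)$ if $k\ge1$. Translate fixed disjoint edges $e(a_i,t_i)o(a_i',t_i')$ by a common vector of position $p+O(1/n)$. The probability that they all belong to the matching tends to $\det\big(\mathsf S(a_i-a_j',t_i-t_j')\big)_{i,j}$.
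\end{enumerate}
\end{thm}

In (2), the three lozenge densities are the angles of the triangle $0,-1,\xi$ divided by $\pi$, so no such point is frozen. This part is what one expects from the limit shape of the hexagon~\cite{CLP98} and bulk universality~\cite{Agg23}; here it comes directly from the formula.

For the edge, fix $0<\phi\le\pi/6$ and put $a_*=2n\cos(\frac\pi3-\phi)$, $t_*=2n\cos(\frac\pi3+\phi)$,
\[
\varpi=\frac{\sin(\pi/3-\phi)}{\sin(\pi/3+\phi)},\qquad L=\frac{(n\sin^23\phi)^{1/3}}{2\cdot3^{1/6}\sin(\pi/3+\phi)}.
\]
For $T$ in a finite set, record each occupied site $(a,t)$ as a point $(T,x)$, where
\begin{equation}
\label{eq:scaling}
t=\Big\lfloor t_*+\frac{2L^2T}{\varpi(1-\varpi)}\Big\rfloor,\qquad x=\frac{a-a_*+\varpi(t-t_*)}{L}.
\end{equation}
For two points $(T,x)$ and $(T',x')$, write $E_\pm(Z)=e^{Z^3/3\pm TZ^2-xZ}$, define $E'_\pm$ likewise from $(T',x')$, and let
\[
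\mathsf H=\one_{T>T'}\,\big(4\pi(T-T')\big)^{-1/2}e^{-(x-x')^2/(4(T-T'))}.
\]
In the next statement, each integral includes a factor $1/(2\pi\ii)$ and runs from $\infty e^{-\ii\pi/3}$ to $\infty e^{\ii\pi/3}$ in the right half-plane.

\begin{thm}
\label{thm:edge}
The point process \eqref{eq:scaling} converges in law, jointly with its numbers of points in half-lines $\{T\}\times(x,\infty)$, to the following limit.
\begin{enumerate}
\item If $\phi<\pi/6$, the limit is determinantal with kernel
\begin{equation}
\label{eq:Airy}
-\mathsf H+\iint\frac{E_+(Z)E_-'(W)}{Z+W}\,\dd Z\,\dd W.
\end{equation}
Thus the top paths converge in finite-dimensional distributions to the Airy line ensemble minus $T^2$.
\item If $\phi=\pi/6$ and all $T\ge0$, the limit is Pfaffian with kernel
\begin{align*}
\mathsf K_{11}&=\erf\frac{x-x'}{2\sqrt{T+T'}}+\int\frac{E_+(Z)-E_+'(Z)}Z\,\dd Z-\iint\frac{(Z-W)E_+(Z)E_+'(W)}{ZW(Z+W)}\,\dd Z\,\dd W,\\
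\mathsf K_{12}&=-\mathsf H+\frac12\int E_-'(W)\,\dd W+\iint\frac{(Z-W)E_+(Z)E_-'(W)}{2Z(Z+W)}\,\dd Z\,\dd W,\\
\mathsf K_{22}&=-\iint\frac{(Z-W)E_-(Z)E_-'(W)}{4(Z+W)}\,\dd Z\,\dd W.
\end{align*}
The error function is read as $\operatorname{sgn}(x-x')$ when $T=T'=0$.
\end{enumerate}
\end{thm}

Up to conjugation and transposition, \eqref{eq:Airy} is the extended Airy kernel~\cite{PS02,Joh03} in the variable $x+T^2$. At $T=T'=0$, part (2) is the GOE limit of~\cite{ACJ23}. Kernels of this kind describe the orthogonal--unitary transition and half-space growth~\cite{FNH99,SI04,DY25}. We do not treat asymptotics for general weights, or local limits at the other points of the two straight sides $\phi=0$ and $\phi=\pi/6$.

\section{Properties of the integrand}
\label{sec:kernel}

Write
\[
\sigma z=-\frac z{1+z},\quad \tau z=-1-z,\quad u=\frac{1+z}{z^2},\quad v=z(1+z),\quad q=1+v.
\]
The involutions $\sigma$, $\tau$ and $z\mapsto1/z$ generate a group of order six, and each changes the sign of $\eta$. Also $u\circ\sigma=u$, $v\circ\tau=v$, $\dd\eta/\dd z=-2q^2/v^2$, and
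\begin{equation}
\label{eq:factor}
\eta(z)^2-\eta(w)^2=\frac{4(w-z)(1+z+w)N(z,w)}{v(z)^2v(w)^2},
\end{equation}
where $N=(1-zw)(1+z+zw)(1+w+zw)(z+w+zw)$. The following identities are proved in Section~\ref{sec:identities}.

\begin{prop}
\label{prop:f}
The finite poles of $f_m$ lie in $\{0,-1\}$, and $f_m(\tau z)=(-1)^mf_m(z)$. We have $f_m\sim z^{-m}$ at $0$ and $f_m\sim\kappa_mz^{-m}$ at $\infty$. Moreover
\begin{gather}
f_{m+1}=\tfrac12\eta f_m+b_mf_{m-1},\qquad b_m=\frac{\kappa_m}{\kappa_{m-1}}=\frac{3(9m^2-1)}{4(4m^2-1)}\qquad(m\ge1),\label{eq:rec}\\
(-1)^m(1+z)f_m(\sigma z)=f_m(z)+(-1)^mzf_m(1/z),\label{eq:three}\\
f_{m+1}(z)f_m(1/z)+f_m(z)f_{m+1}(1/z)=\kappa_m\,q/z.\label{eq:cas}
\end{gather}
\end{prop}

We have $\ell_c(\tau z)=(z+c)(1+cz)/(1+z)^2$. For $c\ne1$, the zeros of $\ell_c(1/z)$ are $z_c$ and $\tau z_c$. Comparing zeros, poles and the behaviour at $0$ gives
\begin{equation}
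\label{eq:Q}
Q_c(z)=\tfrac14c^2(1-c)^2\big(\eta(z_c)^2-\eta(z)^2\big)\quad(c\ne1),\qquad Q_1=1.
\end{equation}
In particular, $Q_c$ does not vanish at the zeros of $\eta$ when $c\notin\{\frac12,2\}$.

\begin{lem}
\label{lem:D}
Let $c\notin\{\frac12,2\}$ and regard $D=D_m^c(z,w)$ as a function of $z$.
\begin{enumerate}
\item $D\circ\tau=(-1)^mD$, and \eqref{eq:three} holds with $D$ in place of $f_m$.
\item The finite poles of $\ell_c(z)\ell_c(\tau z)D$ lie in $\{0,-1\}$. Also $\ell_cD=O(z^{-m-2})$ at $0$, and $D=O(z^{-m})$ at $\infty$.
\item $D_m^c(1/w,w)=-\eta(w)q(w)/(wQ_c(w))$, and $D^c_m(z,1)$ vanishes at the zeros of $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $D$ is a combination of $f_m$ and $\eta f_{m+1}$ whose coefficients depend on $z$ only through $\eta^2$. Both functions have the properties in (1). The function $D_m(z,z_c)$ vanishes at $z_c$ and $\tau z_c$, which cancels the factor $\ell_c(1/z)$ of $Q_c$. With Proposition~\ref{prop:f}, this gives (2). If $\eta(z)^2=\eta(w)^2$, then $D_m^c(z,w)=D_m(z,w)/Q_c(w)$. Hence (3) follows from \eqref{eq:cas} and the definition of $D_m$.
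\end{proof}

Let $\cK=\cK_n$ and $\cP=\cP_n$ be as in Theorem~\ref{thm:main}, and note that $\cK$ is antisymmetric. By \eqref{eq:cas}, $f_n(1)f_{n-1}(1)=\frac32\kappa_{n-1}$. It follows that for $c_0=c_1=1$ these are the functions \eqref{eq:Kuniform}, so Theorem~\ref{thm:uniform} is a special case of Theorem~\ref{thm:main}. Put
\[
\g_k=e(k,k+1),\quad \rho(w)=\frac{1-w^2}{w(w+c_0)(1+c_0w)},\quad d=(1-c_0)(1-c_1),\quad\delta=\frac d{2c_0c_1}.
\]

\begin{lem}
\label{lem:res}
Both $\cK$ and $\cP$ are $O(z^{-2n})$ at $z=0$. We have $\Res_{z=1/w}\cK=\rho(w)$ and $\cP(1)=1/(1+c_0)$. As $w\to0$, $\Res_{z=\sigma w}\cK$ is $O(1/w)$, and it is $O(w)$ if $c_1=1$.
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{lem:D}(2), since $\mu/\eta^2\sim z^3/4$. The derivative of $\eta^2$ at $1/w$ is $4\eta(w)q(w)^2/(1+w)^2$. By Lemma~\ref{lem:D}(3) and $\omega_0+\omega_1=1$,
\[
\Res_{z=1/w}\cK=\frac{\nu(1/w)\nu(w)\,\eta(w)(1+w)^2}{4w^2Q_{c_0}(w)Q_{c_1}(w)}=\frac{1-w}{w(1+w)\,\ell_{c_0}(\tau w)}=\rho(w).
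\]
The numerator of $\cK$ is divisible by $(w-z)^2$. So near $(1,1)$,
\begin{equation}
\label{eq:near1}
\cK(z,w)=\frac{w-z}{1-zw}\,k(z,w)
\end{equation}
with $k$ holomorphic. The residue just computed gives $k(1,1)=(1+c_0)^{-2}$, and hence the value of $\cP(1)$. Finally, Lemma~\ref{lem:D}(1) gives $D_m^c(\sigma w,w)=\frac w{1+w}D^c_m(1/w,w)$. The residue at $\sigma w$ is therefore $O\big(w^3\prod_i\ell_{c_i}(w)^2/Q_{c_i}(w)\big)$. Each factor of the product is $O(w^{-2})$, and equals $1$ if $c_i=1$.
\end{proof}

\begin{lem}
\label{lem:even}
Let $1\le k\le n$. For generic $w$, the residues of $\chi_{\g_k}(z)\cK(z,w)$ at $z=0,1,\sigma w,1/w$ sum to zero. So do the residues of $\chi_{\g_k}\cP$ at $0$ and $1$.
\end{lem}

\begin{proof}
The function
\[
\chi_{\g_k}(z)\nu(z)=\frac{-2(-v)^k}{2-v}\prod_{i=0,1}\ell_{c_i}(z)\ell_{c_i}(\tau z)
\]
is $\tau$-invariant. By Lemma~\ref{lem:D}, $\chi_{\g_k}\cK$ is odd under $\tau$ and is $O(z^{2k-2n-3})$ at infinity. Its residues therefore sum to zero, and they agree at points exchanged by $\tau$. The singularities at $w$ and $\tau w$ are removable, so the only poles are the four listed points and their images under $\tau$. The same argument applies to $\cP$, where the denominator $\eta(z)^2$ cancels by Lemma~\ref{lem:D}(3).
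\end{proof}

The coefficients $\omega_i$ are chosen to make the next lemma true.

\begin{lem}
\label{lem:odd}
For $t\ge1$, $\ \Res_{z=0}\chi_{o(t-1,t)}(z)\cK(z,w)=-\one_{t=1}\,\delta\,\cP(w)$.
\end{lem}

\begin{proof}
Put $\cK^\circ=\frac{1+z}{z+c_1}\cK$, so that $\chi_{o(t-1,t)}\cK=z^{-2}(-u)^{-t}\cK^\circ$. The map $\sigma$ fixes $0$, preserves $u$, and changes the sign of $\dd z/z^2$. It is therefore enough to prove
\begin{equation}
\label{eq:asym}
\cK^\circ(z,w)-\cK^\circ(\sigma z,w)=2\delta\,\cP(w)/z+O(1).
\end{equation}
Let $\check D_m^c(z,w)=(-1)^mzD_m^c(1/z,w)=O(z^{m+1})$. Since $\mu(\sigma z)=-(1+z)^2\mu(z)$, Lemma~\ref{lem:D}(1) shows that $\cK^\circ(\sigma z,w)$ is obtained from $\cK^\circ(z,w)$ by replacing every $D$ by $D+\check D$. The terms containing $\check D_n$ are $O(z)$. So the left side of \eqref{eq:asym} is
\begin{equation}
\label{eq:asym2}
-\frac{z^3+O(z^4)}4\,\ell_{c_0}(z)\ell_{c_1}(z)\nu(w)\big(\omega_0D_n^{c_0}\check D_{n-1}^{c_1}+\omega_1D_n^{c_1}\check D_{n-1}^{c_0}\big)+O(z).
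\end{equation}
If $c_1=1$, this is $O(z)$ and $\delta=0$, as required.

Otherwise write $\kappa=\kappa_{n-1}$, $\eta_i=\eta(z_{c_i})$, and
\[
\mathsf U_i=\frac{\eta f_{n-1}-\eta_is_i^{-1}f_n}{\kappa Q_{c_i}},\qquad
\mathsf V_i=\frac{\eta f_n-\eta_is_if_{n-1}}{\kappa Q_{c_i}},\qquad
\Theta=\omega_0\mathsf U_0\mathsf V_1+\omega_1\mathsf U_1\mathsf V_0.
\]
Then $f_{n-1}^{c_i}=\mathsf V_i$. By \eqref{eq:rec} and \eqref{eq:Q}, $f_n^{c_i}-\mathsf U_i$ is a constant multiple of $f_n$, so $D_n^{c_i}=\mathsf U_i(z)f_n(w)-f_n(z)\mathsf U_i(w)$. As $z\to0$, we get
\[
D_n^{c_i}\sim-z^{-n}\mathsf U_i(w),\qquad \check D_{n-1}^{c_i}\sim(-1)^n\kappa z^n\mathsf V_i(w).
\]
The coefficient of $1/z$ in \eqref{eq:asym2} is thus $\frac14(-1)^n\kappa d^2\nu(w)\Theta(w)$.

On the other hand, $\eta(1)=0$ and \eqref{eq:Q} give
\[
D_n^{c_i}(1,w)=\frac{f_n(1)}{\eta_is_i}\,\eta(w)\mathsf V_i(w),\qquad
D_{n-1}^{c_i}(1,w)=\frac{s_if_{n-1}(1)}{\eta_i}\,\eta(w)\mathsf U_i(w).
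\]
We have $\omega_0s_1=(-1)^n\omega_1s_0$. Also $(1+c_i)\ell_{c_i}(1)=-c_i(1-c_i)\eta_i$, so $(1+c_0)\nu(1)=\frac16c_0c_1d\,\eta_0\eta_1$. Hence
\[
\cP(w)=-(1+c_0)\cK(1,w)=\tfrac14(-1)^n\kappa\, c_0c_1d\,\nu(w)\Theta(w),
\]
and \eqref{eq:asym} follows.
\end{proof}

\section{Proof of the main result}
\label{sec:main}

Direct substitution shows that $\x\mapsto\chi_\x(z)$ and $\epsilon_\pm$ are annihilated by $K$ on $\mathbb G$. Therefore so is
\[
\x\mapsto\langle\x,\y\rangle=-\Res_{w=0}\chi_\x(1/w)\chi_\y(w)\rho(w).
\]

\begin{lem}
\label{lem:Gamma}
The matrix $\Gamma$ is antisymmetric, and $K\Gamma=\mathbb I$ on $\mathbb G$.
\end{lem}

\begin{proof}
For even $\x,\y$, the residue in the definition of $\Gamma$ is $\langle\x,\y\rangle$, and the residue of the same form at infinity is $\langle\y,\x\rangle$. The other poles are $\pm1$, so
\[
\langle\x,\y\rangle+\langle\y,\x\rangle=\tfrac12\epsilon_+(\x)\epsilon_+(\y)-\tfrac12\epsilon_-(\x)\epsilon_-(\y).
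\]
This is equivalent to $\Gamma(\x,\y)+\Gamma(\y,\x)=0$.

If $\y=o(a',t')$, then $\Gamma(\cdot,\y)$ equals $\langle\cdot,\y\rangle$ at even vertices with $t>t'$, and vanishes elsewhere. Only the rows $o(a,t')$ need checking, and they give $-\Gamma(e(a,t'+1),\y)=\one_{a=a'}$.

If $\y=e(a',t')$, then $\Gamma(\cdot,\y)$ equals $\langle\cdot,\y\rangle-(\epsilon_+-B)B(\y)$, except that it vanishes at odd vertices with $t\ge t'$. Only the rows $e(a,t')$ need checking. For $t'\ge1$ they give $\Gamma(o(a,t'-1),\y)=\one_{a=a'}$. For $t'=0$ they give $\Res_{w=0}w^{a'-a-1}=\one_{a=a'}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:uniform} and~\ref{thm:main}]
Call a vertex \emph{admissible} if Theorem~\ref{thm:main} applies to it. For admissible $\y$ and any $\x\in\mathbb G$, let $G(\x,\y)$ be the right side of \eqref{eq:main}, and let $-I(\x,\y)$ be its last term. Write $\Phi=\Phi_n$ and $\psi=\Phi-B$. By Lemma~\ref{lem:Gamma}, $KG(\cdot,\y)=\one_\y$.

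By Lemma~\ref{lem:res}, if $\chi_\x$ is regular at $0$, the residue at $z=\sigma w$ integrates to zero in $w$. So the two radii in \eqref{eq:main} may be exchanged, and $G$ is antisymmetric on admissible vertices. We now evaluate $G(\cdot,\y)$ at the neighbours of $G_n$ in $\mathbb G$. Let $\y$ have coordinates $(a',t')$.

\smallskip\noindent
\textbf{Case (i)}: $\x=o(2n+1-t,t)$ or $\x=e(2n+2,0)$. Here $\chi_\x=O(z^{2n})$, so $I(\x,\y)=\Phi(\x)=0$. Also $B(\x)=0$, and $\Gamma(\x,\y)=0$ for odd $\y$. Let $\y$ be even, so that $a'+t'\le2n+1$. If $\x$ is odd, then $\Gamma(\x,\y)=0$ for reasons of degree. If $\x=e(2n+2,0)$, then
\[
\Gamma(\x,\y)=[w^{2n+1-a'}]\frac{\Pi_{t'}(w)}{1-w^2}-B(\y)=0,
\]
since both terms are the sum of the coefficients of $\Pi_{t'}$ in degrees congruent to $a'+1$ modulo $2$. Thus $G(\x,\y)=0$.

\smallskip\noindent
\textbf{Case (ii)}: $\x=o(t-1,t)$ with $t\ge1$. Since $a'\ge t'$, we have $\Gamma(\x,\y)=0$. Lemma~\ref{lem:odd} gives $I(\x,\y)=-\one_{t=1}\delta\Phi(\y)$. Taken at $w=1$, it gives $\Phi(\x)=-\one_{t=1}\delta$. Thus $G(\x,\y)=\one_{t=1}\delta\psi(\y)$.

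\smallskip\noindent
\textbf{Case (iii)}: $\x=\g_k$ with $1\le k\le n$. Since $\Res_{z=1}\chi_\x=-\frac12(1+c_0)\epsilon_+(\x)$, Lemmas~\ref{lem:res} and~\ref{lem:even} give
\[
I(\x,\y)=\langle\x,\y\rangle-\tfrac12\epsilon_+(\x)\Phi(\y),\qquad\Phi(\x)=\tfrac12\epsilon_+(\x).
\]
If $\y$ is odd and $t'\ge k+1$, the function defining $\langle\x,\y\rangle$ is $O(w^{a'+t'-2k-1})$ and has no residue. So for every $\y$ we have $\Gamma(\x,\y)=\langle\x,\y\rangle-(\epsilon_+(\x)-B(\x))B(\y)$. Adding up,
\[
G(\g_k,\y)=\tfrac12\epsilon_-(\g_k)\psi(\y)=-\one_{k=1}\,c_0c_1\delta\,\psi(\y).
\]

\smallskip
The function $\Lambda(\x)=c_1\Res_{z=0}\chi_\x(z)/z$ is annihilated by $K$. It equals $-1$ at $o(0,1)$ and $c_0c_1$ at $\g_1$. It vanishes at the other vertices of the three cases, and whenever $a\ge2$. Hence
\[
F=G(\cdot,\y)+\delta\psi(\y)\Lambda
\]
vanishes in all three cases, and agrees with $G(\cdot,\y)$ at admissible vertices.

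The three cases contain all the outside neighbours of vertices of $G_n$ other than $e(1,0)$ and $o(0,0)$. So $K_nF=\one_\y$ in all rows but these. If $n$ is even, we change $F(o(0,0))$, which enters only the row $e(1,0)$, so that this row holds too. For either parity we obtain $K_nF=\one_\y+h(\y)\one_{\mathbf b}$ for some number $h(\y)$. Therefore
\[
G(\x,\y)-K_n^{-1}(\x,\y)=K_n^{-1}(\x,\mathbf b)\,h(\y)
\]
for admissible $\x,\y$. The left side is antisymmetric and the right side has rank at most one, so both vanish.
\end{proof}

\section{Proofs of the identities for the ASM polynomials}
\label{sec:identities}

\begin{proof}[Proof of Proposition~\ref{prop:f}]
The poles of $f_m$ and its behaviour at $0$ and $\infty$ are clear from the definition. Let $\wp(s)=s(1-s)(s+z)$ and $x=s+(z-1)/3$, and put
\begin{equation}
\label{eq:h}
h_m(z)=\int_0^1\wp^m\,\dd s,\qquad \tilde h_m(z)=\int_0^1x\wp^m\,\dd s.
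\end{equation}
Expanding $s+z=s(1+z)+(1-s)z$ and using \eqref{eq:refined}, we find
\[
f_m=\frac{h_m(z)}{v^m\,h_m(0)},\qquad h_m(0)=\frac{(2m)!\,m!}{(3m+1)!}.
\]
The substitution $s\mapsto1-s$ now gives the symmetry under $\tau$.

With $\Delta=v\eta$, we have $\wp=-x^3+qx/3+\Delta/27$, and so $x\wp'=3\wp-2qx/3-\Delta/9$. The derivatives of $\wp^{m+1}$, $x\wp^{m+1}$ and $x^2\wp^{m+1}$ integrate to zero. This gives $\int_0^1x^2\wp^m\,\dd s=qh_m/9$ and
\begin{align*}
(3m+4)h_{m+1}&=(m+1)\big(\tfrac19\Delta h_m+\tfrac23q\tilde h_m\big),\\
(3m+5)\tilde h_{m+1}&=(m+1)\big(\tfrac2{27}q^2h_m+\tfrac19\Delta\tilde h_m\big).
\end{align*}
Eliminating $\tilde h$ and using $4q^3-\Delta^2=27v^2$, we get
\[
3(3m+2)(3m+4)h_{m+1}=(m+1)\big((2m+1)\Delta h_m+mv^2h_{m-1}\big),
\]
which is \eqref{eq:rec}.

Since $\sigma$ and $z\mapsto1/z$ change the sign of $\eta$, all three terms of \eqref{eq:three} satisfy \eqref{eq:rec}. Both sides equal $1+z$ for $m=0$ and $(1-z)(1+z)^2/z$ for $m=1$, which proves \eqref{eq:three}. Likewise, \eqref{eq:rec} shows that the left side of \eqref{eq:cas} is multiplied by $b_m$ when $m-1$ is replaced by $m$. It equals $q/z$ for $m=0$.
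\end{proof}

\section{A recurrence and the centre of the hexagon}
\label{sec:centre}

From now on $c_0=c_1=1$, and $C,c$ denote positive constants. Write $(F\wedge G)(z,w)=F(z)G(w)-G(z)F(w)$, and similarly for functions of vertices. The recurrence \eqref{eq:rec} gives, for $m\ge1$,
\begin{equation}
\label{eq:Dlower}
\kappa_mD_{m-1}=(\eta f_m)\wedge f_{m+1}.
\end{equation}
We use this with $m=0$ to define $D_{-1}$, and then \eqref{eq:Kuniform} to define $\cK_0$ and $\cP_0$. Both are regular at $z=0$, and $\cP_0=2\cK_0(\cdot,1)$ equals $1/2$ at $1$.

\begin{lem}
\label{lem:tele}
Put $\psi_j=\Phi_j-B$. For vertices of $G_n$ with $a\ge1$,
\[
\cK_n=\cK_0+\sum_{j=1}^n\cP_j\wedge\cP_{j-1},\qquad K_n^{-1}=\Gamma-\sum_{j=1}^n\psi_j\wedge\psi_{j-1}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:rec} and \eqref{eq:Dlower}, $\kappa_{j-1}D_{j-1}=2f_{j+1}\wedge f_{j-1}$ and
\[
D_j-D_{j-2}=\big(\eta(z)^2-\eta(w)^2\big)f_j(z)f_j(w)/(2\kappa_j).
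\]
Multiplying these gives $\cK_j-\cK_{j-1}=\cP_j\wedge\cP_{j-1}$. The second formula follows from \eqref{eq:main}, since $\cK_0$ does not contribute to the integral and $\Phi_0=0$.
\end{proof}

At the vertices $o(k,k)$, this is the condensation recurrence of~\cite[Section 5]{AC21}.

\begin{proof}[Proof of Theorem~\ref{thm:centre}]
Let $\tilde f_m$ be the common value of the two sides of \eqref{eq:three}, and put
\[
P_m=\frac{\mu\,(f_m\tilde f_{m+1}+f_{m+1}\tilde f_m)}{2\kappa_m},\qquad W_m=\frac{\mu\eta f_m\tilde f_m}{\kappa_m}.
\]
These functions are $\sigma$-invariant, so they cannot have a simple pole at the fixed point $-2$. Hence they are Laurent polynomials in $u$. Since $\tilde f_m=O((1+z)^{m+1})$ at $-1$, we may write $P_m=\sum_{k\ge-1}P_{m,k}u^k$. For example,
\[
P_0=1-\frac1u,\qquad W_0=2-\frac4u,\qquad W_1=\frac{(u-2)^2}u.
\]
We write $J=\eta^2=(u-2)^2(1+4u)/u^2$.

By \eqref{eq:three}, $P_m=\cP_m+O(z)$ at $0$, and $P_m=\cP_m=1/2$ at $z=1$, where $u=2$. Therefore
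\[
\psi_j=\sum_kP_{j,k}\,m_k+\tfrac12\epsilon_-,\qquad m_k(\x)=\Res_{z=0}\chi_\x u^k-2^k\epsilon_+(\x)\in\mathbb Z[1/2].
\]
For large $k$ the only poles of $\chi_\x u^k\dd z$ are $0$ and $1$, so $m_k(\x)=0$. Let $R_n=\sum_{j=1}^nP_j\wedge P_{j-1}$. By Lemma~\ref{lem:tele}, $K_n^{-1}(\x,\y)-\Gamma(\x,\y)$ is a fixed finite combination, over $\mathbb Z[1/2]$, of coefficients of $R_n$ and of $P_n-P_0$. The latter occur only with a factor $\epsilon_-$, which is supported on the vertices $e(a,0)$.

The first identity of Lemma~\ref{lem:tele} uses only \eqref{eq:rec}, and it is quadratic in the solution of \eqref{eq:rec} at $z$ and in that at $w$. Expand $D_nD_{n-1}$ using \eqref{eq:Dlower}, and polarize in both solutions. With primes denoting the second variable, we obtain
\begin{equation}
\label{eq:Omega}
\begin{gathered}
(J-J')R_n=\Omega_n-\Omega_0,\\
\Omega_n=(J+J')P_nP_n'-b_{n+1}(W_{n+1}W_n'+W_nW_{n+1}').
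\end{gathered}
\end{equation}

Now work with Laurent series at $z=-1$, where $u$ is a local coordinate. The ratio $r_m=f_{m+1}/f_m$ has a simple pole, and $\tilde r_m=\tilde f_{m+1}/\tilde f_m$ has a simple zero. They satisfy
\[
r_m=\tfrac12\eta+b_m/r_{m-1},\qquad \tilde r_m=b_{m+1}/(\tilde r_{m+1}-\tfrac12\eta).
\]
Thus, for large $m$, each of their coefficients is a fixed polynomial in finitely many $b_{m+i}$. Since $b_m\to27/16$, they converge coefficientwise to the two roots of $r^2=\eta r/2+27/16$. By \eqref{eq:cas}, $f_m\tilde f_m(r_m-\tilde r_m)=(-1)^m\kappa_mq$. As $J+27=4(1+u)^3/u^2$, it follows that
\[
(-1)^mP_m\to P_\infty=\frac{u-2}{2u\sqrt{1+u}},\qquad(-1)^mW_m\to4P_\infty.
\]
The series $P_\infty$ has dyadic coefficients.

Finally, $u^2u'^2(J-J')/4=(u-u')(u^2u'^2-3uu'-u-u')$ has lowest homogeneous part $u'^2-u^2$, which is monic in $u'$. So \eqref{eq:Omega} expresses each coefficient of $R_n$, degree by degree, as a fixed finite dyadic combination of coefficients of $\Omega_n-\Omega_0$. Hence $R_n$ converges coefficientwise to
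\begin{equation}
\label{eq:Rinf}
R_\infty=\frac{(J+J'+54)P_\infty P_\infty'-\Omega_0}{J-J'},
\end{equation}
and this series has dyadic coefficients. Theorem~\ref{thm:local} gives the last assertion.
\end{proof}

\section{The limit shape}
\label{sec:shape}

\subsection{Size of the integrand}

We use the coordinate $\theta=\alpha+\ii\beta$, with
\[
z=\frac{\sin\theta}{\sin(\pi/3-\theta)},\qquad\eta=3\sqrt3\cot3\theta,\qquad\lambda=\cot\frac{3\theta}2.
\]
The strip $-\pi/6<\alpha<5\pi/6$ covers the sphere cut along the segment from $e^{-2\pi\ii/3}$ to $e^{2\pi\ii/3}$. Let $\Sigma$ be the open segment, which is the image of the line $\alpha=-\pi/6$. The strip $-\pi/6<\alpha<\pi/3$ covers the half-plane $\Re z>-1/2$; let $H$ be this half-plane with $0$ removed. The line $\alpha=\pi/6$ is an arc of the unit circle through $1$. We have $|\lambda|=1$ on the lines $\alpha=\pm\pi/6$, and $|\lambda|>1$ between them.

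\begin{lem}
\label{lem:growth}
Locally uniformly on $\mathbb C\setminus\{0,-1,e^{\pm2\pi\ii/3}\}$, we have $|f_m|\le C\sqrt{\kappa_m}\,|\lambda|^m$. Consequently
\begin{equation}
\label{eq:kn}
\cK_n(z,w)=\big(\lambda(z)\lambda(w)\big)^{2n}\,\frac{(w-z)\,k_n(z,w)}{N(z,w)},
\end{equation}
where the $k_n$ are holomorphic and locally uniformly bounded on $H^2$. They are $O(e^{\varepsilon n})$ locally uniformly on $(H\cup\Sigma)^2$, for each $\varepsilon>0$.
\end{lem}

\begin{proof}
On $\Sigma$ we have $\cot3\theta=\ii y$ with $y=-\tanh3\beta$. By \eqref{eq:rec}, the numbers $x_m=\ii^{-m}f_m/\sqrt{\kappa_m}$ are real and satisfy
\[
\mathsf a_{m+1}x_{m+1}+\mathsf a_mx_{m-1}=2yx_m,\qquad \mathsf a_m=\sqrt{16b_m/27}\downarrow1.
\]
Let $\mathsf E_m=(\mathsf a_mx_{m-1}-yx_m)^2+(\mathsf a_m^2-y^2)x_m^2$. The recurrence gives
\[
\mathsf E_{m+1}-\mathsf E_m=(\mathsf a_{m+1}^2-\mathsf a_m^2)x_m^2\le0.
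\]
Since $\mathsf E_1$ is bounded on $\Sigma$, we get $|x_m|\le C\cosh3\beta$. The function $e^{\theta^2}f_m\lambda^{-m}/\sqrt{\kappa_m}$ is holomorphic on $-\pi/6\le\alpha\le5\pi/6$, tends to zero at infinity, and is bounded on the boundary uniformly in $m$. The maximum principle gives the first claim.

The function $D_m$ is divisible by $(w-z)(1+z+w)$. The bounds on $k_n$ now follow from \eqref{eq:factor} and the maximum principle on small discs. In $H$ we apply it to $D_m\lambda(z)^{-m}$. Near $\Sigma$ we apply it to $D_m$ and use the continuity of $|\lambda|$.
\end{proof}

Apart from $w$ and $\tau w$, the zeros of \eqref{eq:factor} are
\[
g_1w=1/w,\qquad g_2w=-1/(1+w),\qquad g_3w=-1-1/w,\qquad g_4w=\sigma w.
\]
These maps send $\theta$ to $\pi/3-\theta$, $\theta-\pi/3$, $\theta+\pi/3$ and $-\theta$ respectively.

Let $\x,\y$ be vertices not of the form $e(a,0)$, so that $B=\epsilon_+/2$ on them. Let $\gamma=\partial E$ and $\gamma'=\partial E'$ be contours in $H\cup\Sigma$ around $0$. We require $\gamma$ to enclose $1$ if $\x$ is even, and likewise for $\gamma'$ and $\y$. Suppose that $\gamma$ meets each $g_i\gamma'$ transversally or not at all. Then
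\begin{equation}
\label{eq:deform}
K_n^{-1}(\x,\y)=\Gamma(\x,\y)-B(\x)B(\y)+\sum_{i=1}^4M_i-\mathcal I,
\end{equation}
where
\begin{gather*}
\mathcal I=\frac1{(2\pi\ii)^2}\oint_{\gamma'}\oint_\gamma\chi_\x(z)\chi_\y(w)\cK_n\,\dd z\,\dd w,\\
M_i=\frac1{2\pi\ii}\int_{\gamma'\cap g_i^{-1}E}\chi_\x(g_iw)\chi_\y(w)\Res_{z=g_iw}\cK_0\;\dd w.
\end{gather*}
Indeed, $\psi_j(\x)=\frac1{2\pi\ii}\oint_\gamma\chi_\x\cP_j$. So by Lemma~\ref{lem:tele}, $K_n^{-1}$ is $\Gamma-\mathcal I$ plus the same double integral with $\cK_0$. We compute its inner integral by residues; the pole $z=1$ contributes $-B(\x)B(\y)$.

The residue of $\cK_0$ at $g_1w$ is $\rho(w)$. Since $\cK_0/(\mu(z)\mu(w))$ is odd under $\tau$ in each variable, all four residues are $\mu(g_iw)\mu(w)\eta(w)$ times a Laurent monomial in $w$ and $1+w$. So the integrands of $M_2,M_3,M_4$ have no finite poles outside $\{0,-1\}$ in the region where both $w$ and $g_iw$ have real part at least $-1/2$.

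\subsection{Contours}

For $p=(X,Y)=r(\cos\phi,\sin\phi)$, let $U_p=\Re S_p$, where
\begin{equation}
\label{eq:S}
\begin{gathered}
S_p=2\log\lambda+2X\log z+(\sqrt3\,Y-X)\log(1+z),\\
\frac{\dd S_p}{\dd\theta}=-6\,\frac{1-r\cos(\theta-\phi)}{\sin3\theta}.
\end{gathered}
\end{equation}
Let $p^*$ have polar coordinates $r$ and $\phi^*=\pi/3-\phi$. Then $U_{p^*}(\pi/3-\theta)=-U_p(\theta)$. For a vertex $\x$ of position $p$, away from $z=0,1$, the modulus $|\chi_\x\lambda^{2n}|$ is comparable to $e^{nU_p}$ if $\x$ is odd, and to $e^{nU_{p^*}}$ if $\x$ is even.

For $0<r\le1$, the critical points are $\theta_p=\phi+\ii\operatorname{arccosh}(1/r)$ and $\bar\theta_p$. Put $\Psi(p)=U_p(\theta_p)$, so that $\Psi(p^*)=-\Psi(p)$. Define
\[
E_p=\{\cos\alpha>X\cosh\beta\}\cap
\begin{cases}
\{|\alpha|<\pi/6-\varepsilon\}&\text{if }0<\phi<\pi/6,\\
\{-\pi/6<\alpha<\phi\}&\text{if }\pi/6\le\phi<\pi/3,
\end{cases}
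\]
with $\varepsilon>0$ small. We allow $\phi=\pi/6$ only if $r=1$.

These sets are best drawn through the map $\theta\mapsto(\cos\alpha,\sin\alpha)/\cosh\beta$ to the unit disc. It sends $\theta_p$ to $p$, the curve $\cos\alpha=X\cosh\beta$ to the vertical chord through $p$, and vertical lines to radii. In this picture, $g_1$ and $g_4$ are the reflections in the radii of angles $\pi/6$ and $0$, and $g_2,g_3$ are the rotations by $\mp\pi/3$.

\begin{lem}
\label{lem:contour}
On $\partial E_p$, the function $U_p$ attains its maximum only at $\theta_p$ and $\bar\theta_p$. If $\phi>\pi/6$, then $\Psi(p)>0$.
\end{lem}

\begin{proof}
By symmetry take $\beta\ge0$. The chord is the half-circle $\tan(\theta/2)=\varrho e^{\ii\vartheta}$, $0\le\vartheta\le\pi$. If $\theta$ is drawn at $(X,Y')$, then $X\cos\theta+Y'\sin\theta=1$. So \eqref{eq:S} gives
\[
\frac{\dd U_p}{\dd\vartheta}=6(Y'-Y)\,\Im\frac{\sin\theta}{3-4\sin^2\theta}.
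\]
The imaginary part is positive for $0<\vartheta<\pi$, because $\Im\sin\theta>0$. Since $Y'$ decreases with $\vartheta$, the function $U_p$ strictly decreases along the chord on both sides of $p$.

On the line $\alpha=-\pi/6$ we have $U_p=(X+\sqrt3Y)\log|z|$, which decreases towards the real axis. On $\alpha=\pi/6$ we have $U_p=(\sqrt3Y-X)\log|1+z|$, which does the same if $\phi<\pi/6$. By continuity, these two lines may be moved by a small $\varepsilon$. If $\phi>\pi/6$, then on $\alpha=\phi$ below $\theta_p$,
\[
\frac{\dd U_p}{\dd\beta}=-6(1-r\cosh\beta)\frac{\cos3\phi\,\sinh3\beta}{|\sin3\theta|^2}>0.
\]
In this case $\partial E_p$ also crosses the line $\alpha=\pi/6$, where $U_p>0$.
\end{proof}

\begin{lem}
\label{lem:same}
Let $0<r\le1$ and $0<\phi<\pi/6$. Let $\x,\y$ have the same parity and positions tending to $p$. Put $\hat p=p$ if they are odd, and $\hat p=p^*$ if they are even. Let $\gamma=\partial E_{\hat p}$. If $r=1$, this contour may be modified in a small neighbourhood of $\theta_{\hat p}$, provided that $U_{\hat p}\le\Psi(\hat p)+o(1)$ on it. With $\|\x\|=\int_\gamma|\chi_\x\lambda^{2n}\,\dd z|$,
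\[
|K_n^{-1}(\x,\y)|\le C\|\x\|\,\|\y\|+Ce^{n(2\Psi(\hat p)-c)}.
\]
\end{lem}

\begin{proof}
For odd vertices, $\min_\gamma|\lambda|>1$. So $|\psi_j(\x)|\le Ce^{-c(n-j)}\|\x\|$ by Lemma~\ref{lem:growth}, and Lemma~\ref{lem:tele} gives the bound.

For even vertices we use \eqref{eq:deform}. Fix $\alpha_1\in(\pi/6,\phi^*)$. Obtain $\gamma'$ from $\gamma$ by moving the part $\alpha\le\alpha_1$ of the chord a small distance $\varepsilon'$ into $E$. All crossings are then transversal, so $1/|N|$ is integrable. Also $N\neq0$ when both variables are near the critical points. By Lemmas~\ref{lem:growth} and~\ref{lem:contour}, $\mathcal I$ satisfies the stated bound.

In the disc one sees that, up to pieces of length $O(\varepsilon')$, the arcs in $M_1$ and $M_2$ are $\gamma'\cap\{\alpha>\pi/6\}$. Likewise the arc in $M_3$ is $\gamma'\cap\Sigma$, and that in $M_4$ is $\gamma'\cap\{\alpha<\pi/6\}$. Let $\x=e(a,t)$. Up to factors $e^{o(n)}$, the four integrands are bounded by
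\[
\Big|\frac{(1+w)^2}{w}\Big|^t,\qquad\frac{|w|^{a+t}}{|1+w|^a},\qquad\frac{|1+w|^{a+t}}{|w|^t},\qquad\Big|\frac{w^2}{1+w}\Big|^a.
\]
The last two are at most $1$ on the arcs just described. The second is at most $1$ once its arc is moved to $\alpha=\pi/6$. So $M_2,M_3,M_4$ are $O(e^{C\varepsilon'n})$, which suffices because $\Psi(p^*)>0$.

Finally, $\Gamma(\x,\y)-B(\x)B(\y)$ is minus the integral in $M_1$ taken over all of $\gamma'$, by the residues at $0$ and $1$. Adding $M_1$ leaves the complementary arc, which we move to an arc of the unit circle through $-1$. There $|1+w|^{2t}$ is largest at the endpoints. These lie within $O(\varepsilon')$ of the points where $\gamma$ meets $\alpha=\pi/6$. At those points $|1+w|^{2t}=e^{2nU_{p^*}+o(n)}$ and $U_{p^*}<\Psi(p^*)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:shape}}

We begin with (2). Let $\x=e(a,t)$ and $\y=o(a',t')$ have positions $p+O(1/n)$. Use \eqref{eq:deform} with $E=E_{p^*}$ and $E'=E_p$. Since $\Psi(p)+\Psi(p^*)=0$, Lemmas~\ref{lem:growth} and~\ref{lem:contour} and dominated convergence give $\mathcal I\to0$.

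The arc in $M_2$ is empty. The arc in $M_4$ is all of $\gamma'$, and its integrand is holomorphic in $E'$, so $M_4=0$. The arc in $M_3$ lies in $\alpha\le-\phi$, where $|1+w|<1$. Its integrand is $O(|1+w|^{a-t})$, so $M_3\to0$. The arc in $M_1$ runs from $\bar\theta_p$ to $\theta_p$, and the substitution $x=1/w$ gives
\[
\Gamma(\x,\y)+M_1=-\mathsf S(a-a',t-t').
\]
In Theorem~\ref{thm:local}, multiply the even rows and columns by $e^{n\Psi(p)}$ and the odd ones by $e^{-n\Psi(p)}$. This preserves the Pfaffian. By Lemma~\ref{lem:same}, the entries between vertices of the same parity then tend to zero. So the Pfaffian tends to the stated determinant.

For (1), fix $p=rp_0$ in the closed triangle with $r\ge1+\varepsilon$ and $|p_0|=1$. Necessarily $\phi>0$. We have
\[
U_p=rU_{p_0}+2(r-1)\log|\tan(3\theta/2)|.
\]
On $\partial E_{p_0}$, the last term is maximal at $\theta=\phi$. This is because $\tan(3\theta/2)$ has non-negative Taylor coefficients in $\tan(\theta/2)$. On $\partial E_{p_0^*}$ it is maximal at $\phi^*$, because $|\tan(3\theta/2)|\le\max(1,|\tan(3\alpha/2)|)$. So $U_p$ and $U_{p^*}$ have unique maxima on these two contours, at $\phi$ and $\phi^*$, and the maxima add up to zero.

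By \eqref{eq:S}, $U_p$ has positive outward derivative at $\phi$. Hence, if $\gamma'$ is a circle $|\tan(\theta/2)|=\varrho$ slightly inside $\partial E_{p_0}$ and $\gamma=\partial E_{p_0^*}$, then
\[
\max_\gamma U_{p^*}+\max_{\gamma'}U_p<0.
\]
If $\phi=\pi/6$, we also push $\gamma$ past $z=1$, by an amount so small that the inequality persists and no $g_i\gamma'$ is met. The arcs in $M_1,M_2,M_3$ are empty, and $M_4=0$ as before. So for all sites whose position is in a neighbourhood of $p$,
\begin{equation}
\label{eq:onepoint}
\mathbb P[(a,t)\text{ is occupied}]=1+K_n^{-1}(e(a,t+1),o(a,t))=-\mathcal I=O(e^{-cn}).
\end{equation}
Compactness and a union bound complete the proof.\qed

\section{Fluctuations of the frozen boundary}
\label{sec:edge}

We prove Theorem~\ref{thm:edge}. Attach the vertices $e(a,t+1)$ and $o(a,t)$, in this order, to each site with $a>t$. By Theorem~\ref{thm:local} and inclusion--exclusion, the occupied sites form a Pfaffian process. Its kernel is $K_n^{-1}$ on these vertices, with $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ added to the diagonal blocks.

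Let $p=(\cos\phi,\sin\phi)$, and let $\zeta$ be the value of $z$ at $\theta=\phi$, so that $\varpi=1/(1+\zeta)$. Multiply the row and column of $e(a,t+1)$ by
\[
\zeta^a(-1-1/\zeta)^{-t}\lambda(\zeta)^{2n},
\]
and divide those of $o(a,t)$ by the same number. This does not change any Pfaffian. The term $\Gamma$ of the $(1,2)$ entry, together with the added $1$, becomes
\[
-\one_{t>t'}\binom{t-t'}{a'-a}\varpi^{a'-a}(1-\varpi)^{t-t'-a'+a}=-\frac{\mathsf H+o(1)}L
\]
by the local central limit theorem.

By \eqref{eq:S}, $S_p(\theta)-S_p(\phi)\sim-(\theta-\phi)^3/\sin3\phi$, and the same holds for $p^*$. The derivative of $\log z$ at $\theta=\phi$ is $2\sqrt3\sin(\pi/3+\phi)/\sin3\phi$. Substitute
\[
z=\zeta^{-1}e^{-Z/L},\qquad w=\zeta e^{-W/L}.
\]
By the choice of $L$ and \eqref{eq:scaling}, the normalized functions
\[
z^a(-1-z)^t\lambda(z)^{2n}\qquad\text{and}\qquad w^{a'}(-1-1/w)^{-t'}\lambda(w)^{2n}
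\]
converge to $E_+(Z)$ and $E_-'(W)$.

Near $\phi$, the set $\{U_p<\Psi(p)\}$ consists of three sectors. The contour $\partial E_p$ is vertical at $\phi$, so by Lemma~\ref{lem:contour} it lies in the two sectors around the directions $\pm2\pi/3$. We may therefore indent it so that, in a small fixed neighbourhood of $\phi$, it follows the rays $W\in1+e^{\pm\ii\pi/3}\mathbb R_+$, while $U_p\le\Psi(p)-c$ on the rest. We do the same for $\partial E_{p^*}$.

On the rays, Taylor's formula bounds the normalized functions by $Ce^{-c|Z|^3}$ and $Ce^{-c|W|^3}$, for bounded $x,x'$. The remaining parts contribute $O(e^{-cn})$ by Lemma~\ref{lem:growth}, since $1/|N|$ is at most a power of $L$ on the contours used below. This justifies passing to the limit under the integrals.

\smallskip\noindent
\textbf{Case (i)}: $\phi<\pi/6$. For the $(1,2)$ entry, use \eqref{eq:deform} with the indented contours. All $M_i$ vanish, as in \eqref{eq:onepoint}. The functions $k_n$ in \eqref{eq:kn} are equicontinuous, and $\lambda(1/w)\lambda(w)=1$. So the exact residue in Lemma~\ref{lem:res} gives
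\[
\big(\lambda(z)\lambda(w)\big)^{-2n}\cK_n(z,w)=\frac{\rho(w)}{z-1/w}+O(1)\sim-\frac{1-\zeta}{1+\zeta}\,\frac L{Z+W}.
\]
The remaining factors $-\frac{1+z}{z(1-z)}$ and $\frac1w$ of $\chi_{e(a,t+1)}$ and $\chi_{o(a',t')}$ contribute $\frac{1+\zeta}{1-\zeta}$, and $\dd z\,\dd w\sim L^{-2}\dd Z\,\dd W$. Thus $L$ times the $(1,2)$ entry tends to \eqref{eq:Airy}. By Lemma~\ref{lem:same}, the $(1,1)$ and $(2,2)$ entries are $O(L^{-2})$, so they disappear in the limit.

\smallskip\noindent
\textbf{Case (ii)}: $\phi=\pi/6$, so that $\zeta=1$. Here we use \eqref{eq:main} directly. Take two $\sigma$-symmetric indented copies of $\partial E_p$, nested at distance of order $1/L$ inside $|\alpha|<\pi/6$. No pole is crossed in moving the small circles to them. By \eqref{eq:near1} and Lemma~\ref{lem:growth},
\[
\frac{\cK_n(z,w)}{(\lambda(z)\lambda(w))^{2n}}\to\frac{Z-W}{4(Z+W)},\qquad\frac{\cP_n(z)}{\lambda(z)^{2n}}\to\frac12,\qquad-\frac{1+z}{z(1-z)}\sim-\frac{2L}Z.
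\]
After normalization, $B(e(a,t+1))=-1$. Also $\Gamma(e(a,t+1),e(a',t'+1))$ becomes
\[
2\,\mathbb P\big[\mathrm{Bin}(t+t'+1,\tfrac12)\le a-a'+t\big]-1\longrightarrow\erf\frac{x-x'}{2\sqrt{T+T'}}.
\]
Inserting these in \eqref{eq:main} shows that the entries $(1,1)$, $(1,2)$, $(2,2)$, multiplied by $1$, $L$, $L^2$, tend to $\mathsf K_{11}$, $\mathsf K_{12}$, $\mathsf K_{22}$.

\smallskip
In both cases the rescaled kernels are bounded on compact sets. By Hadamard's inequality, the Fredholm Pfaffians of compactly supported test functions converge, and hence so do the point processes.

It remains to exclude points escaping to $x=+\infty$. On the rays, $|e^{-xZ}|$ and $|e^{-xW}|$ are at most $e^{-x}$ for $x\ge0$. On the rest of the contours, taking $x\le\varepsilon n^{2/3}$ costs a factor at most $e^{C\varepsilon n}$. So for small $\varepsilon$ and $0\le x\le\varepsilon n^{2/3}$, a site is occupied with probability at most $CL^{-1}e^{-x}+Ce^{-cn}$. Larger $x$ are covered by Theorem~\ref{thm:shape}(1). The expected number of points above $x$ is therefore at most $Ce^{-x}+o(1)$, which gives the convergence on half-lines.\qed

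\end{document}
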